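\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\title[Chern slopes of aspherical surfaces]{Aspherical surfaces of general type,
negatively curved K\"ahler surfaces and their Chern slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Surfaces of general type, aspherical manifolds, branched covers}
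\subjclass[2020]{14J29, 14E20, 32Q05, 53C55}

\begin{document}

\begin{abstract}
The \emph{slope} of a surface of general type is the ratio $c_1^2/c_2$ of its
Chern numbers, and a surface is \emph{aspherical} if its universal cover is
contractible. We prove that every rational number in $[2,3]$ is the slope of an
aspherical projective surface. This determines the slopes of aspherical surfaces
of general type with non-negative signature.

We also prove that every rational number in $(5/2,3]$ is the slope of a compact
K\"ahler surface with negative sectional curvature. These surfaces are branched
covers of a single ball quotient, ramified along a prescribed proportion of the
lifts of some totally geodesic curves.
\end{abstract}
\maketitle

\section*{Introduction}

The Chern numbers of a minimal complex surface $S$ of general type are positive,
and by the inequality of Miyaoka and Yau the slope $s(S)=c_1^2(S)/c_2(S)$ is at
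most $3$. In 1984 Sommese (\cite{Som84}) showed that all rational numbers in
$[1/5,3]$ are slopes. The question becomes harder once the topology of the surface
is restricted. For simply connected surfaces, density in $[2,3]$ was proved thirty
years later by Roulleau and Urz\'ua (\cite{RU15}).

At the opposite end from the simply connected surfaces lie the aspherical ones,
whose geography is much less understood (see \cite{ADL} for a discussion).
Quotients of the bidisc have slope $2$ and quotients of the ball have slope $3$.
Kodaira fibrations have slope strictly in between, and Catanese and Rollenske
(\cite{CR09}) found one of slope $8/3$. Mostow and Siu (\cite{MS80}) constructed
the first negatively curved K\"ahler surface that is not a ball quotient.

Further examples followed: see \cite{Zhe96}, \cite{Zhe99}, \cite{Der04} and
\cite{ST22} for negatively curved surfaces, and \cite{Pan11} for surfaces with
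singular metrics of non-positive curvature. As far as we know, it has not been
shown before that the slopes of aspherical surfaces are dense in some subinterval
of $[8/3,3]$, or that the slopes of negatively curved K\"ahler surfaces are dense
in any interval.

Sommese varies the slope of a fibred surface by base changes ramified along smooth
fibres. If some fibre has a node, such a base change creates an embedded sphere of
self-intersection $-2$, so the result is not aspherical. We use instead a ball
quotient fibred over a curve with singular fibres of the form $R+kA$, where $R$ is
smooth and totally geodesic. A base change of order $k$ at such a fibre is ramified
only along $R$, and this preserves negative curvature. By choosing the proportion
of the fibres at which we ramify, we obtain the following result.

\begin{mainthm}
Let $r$ be a rational number with $2\leq r\leq 3$. There is an aspherical smooth
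complex projective surface $S$ with ample canonical bundle and
$c_1^2(S)=r\,c_2(S)$, which admits a locally $\mathrm{CAT}(0)$ length metric.
If $r>5/2$, then $S$ can be chosen to have a K\"ahler metric of negative sectional
curvature.
\end{mainthm}

\begin{table}[!ht]
\centering
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|c|c|c|c|}
\hline
Base & Indices & Slopes & Metric\\
\hline\hline
$C\times C$ & $1,\ 3$ & $[2,\frac83]$ & locally $\mathrm{CAT}(0)$\\
\hline
$M$ & $1,\ \frac N8,\ \frac N4$ &
$\big[\frac{5(N-2)^2}{2N^2-10N+15},\frac{20}7\big]$ & K\"ahler, negative\\
\hline
$M$ & $1,\ 2$ & $[\frac{20}7,3]$ & K\"ahler, negative\\
\hline
\end{tabular}
\medskip
\caption{The covers}\label{tab}
\end{table}

Table \ref{tab} summarizes the construction. Each surface is a branched cover of
the surface in the first column, where $C$ is a curve of genus $2$ and $M$ is a
fixed ball quotient. The second column lists the ramification indices, $N$ being a
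positive multiple of $8$. All rational numbers in the interval of the third column
are attained.

The signature of $S$ is $(c_1^2-2c_2)/3$. Hence the slopes of the aspherical
surfaces of general type with non-negative signature are exactly the rational
numbers in $[2,3]$. We do not decide whether an aspherical surface can have
negative signature, see Remark \ref{open}. The relation of our arguments to earlier
ones is described in Remarks \ref{known} and \ref{ST}.

\medskip

Section \ref{notation} fixes the conventions. In Section \ref{partial} we give two
criteria for the existence of covers ramified over a given proportion of a curve.
In Section \ref{construction} we apply the first of them to a ball quotient and
compute the Chern numbers. Section \ref{metric} contains the construction of the
K\"ahler metrics. In Section \ref{slopes} we prove the theorem and compare it with
the literature.

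\section{Notation}\label{notation}

A \emph{surface} is a smooth connected complex projective surface. Curves on a
surface may be disconnected. \'Etale covers are finite and connected. We write
$$c(X):=(c_1^2(X),c_2(X))=(K_X^2,e(X)),$$
where $e$ is the topological Euler number.

Let $R\subset X$ be a non-empty smooth curve and let $k\geq 1$. We put $t:=1-1/k$
and
$$\gamma_k(X,R):=\big(2t\,K_X\cdot R+t^2R^2,\ -t\,e(R)\big).$$
If $\OO_X(R)$ is a $k$-th power in $\Pic(X)$, there is a cyclic cover $X'\to X$ of
degree $k$, totally ramified over $R$ and \'etale elsewhere. The surface $X'$ is
smooth and $K_{X'}$ is numerically the pull-back of $K_X+tR$. Therefore
\begin{equation}\label{cyclic}
c(X')=k\,\big(c(X)+\gamma_k(X,R)\big).
\end{equation}

\begin{defi}
Let $D$ be a simple normal crossing divisor on a surface $Z$. A finite morphism of
surfaces $\pi\colon X\to Z$ is \emph{adapted to $D$} if it is \'etale over
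$Z\setminus D$ and near each point of $\pi^{-1}(D)$ it has the form
$$(u_1,u_2)\longmapsto(z_1,z_2)=(u_1^{a_1},u_2^{a_2}),$$
where either $D=\{z_1z_2=0\}$, or $D=\{z_1=0\}$ and $a_2=1$.
\end{defi}

Since local units have roots, such a form exists for every choice of coordinates
$z_1,z_2$ in which $D$ has the given equation. The curve $\pi^{-1}(D)$ again has
simple normal crossings. If $X'\to X$ is adapted to $\pi^{-1}(D)$, then $X'\to Z$
is adapted to $D$.

We give the unit ball $\BB^2\subset\C^2$ the K\"ahler metric with potential
$-\log(1-|z|^2)$, whose sectional curvatures lie in $[-4,-1]$. A \emph{ball
quotient} is the quotient of $\BB^2$ by a torsion-free cocompact lattice in
$\mathrm{PU}(2,1)$.

\section{On partially ramified covers}\label{partial}

The following property allows us to multiply the correction term in \eqref{cyclic}
by any rational number between $0$ and $1$.

\begin{defi}
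Let $R\subset X$ be a non-empty smooth curve. The pair $(X,R)$ is
\emph{$k$-flexible} if for every rational $\lambda\in(0,1]$ there are an \'etale
cover $p\colon X_1\to X$ and a union $R_1$ of components of $p^{-1}(R)$ such that
\begin{itemize}
\item[(i)] $R_1\to R$ has degree $\lambda\deg p$ over each component of $R$;
\item[(ii)] $\OO_{X_1}(R_1)$ is a $k$-th power in $\Pic(X_1)$.
\end{itemize}
We then denote by $S_\lambda$ a cyclic cover of $X_1$ of degree $k$ branched along
$R_1$, and we put $S_0:=X$.
\end{defi}

\begin{lem}\label{interp}
If $(X,R)$ is $k$-flexible, then for every rational $\lambda\in[0,1]$
$$\frac{c(S_\lambda)}{\deg(S_\lambda\to X)}=c(X)+\lambda\,\gamma_k(X,R).$$
\end{lem}

\begin{proof}
Let $\lambda>0$. The map $R_1\to R$ is unramified, and the tangent and normal
bundles of $R_1$ are pulled back from $R$. By (i) we get
$\gamma_k(X_1,R_1)=\lambda\deg p\cdot\gamma_k(X,R)$. Since
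$c(X_1)=\deg p\cdot c(X)$, the claim follows from \eqref{cyclic}.
\end{proof}

Our main source of flexible pairs is the next statement.

\begin{prop}\label{fibre}
Let $f\colon X\to B$ be a morphism with connected fibres onto a smooth curve of
positive genus. Let $\Sigma$ be a reduced divisor on $B$ such that
$$f^*\Sigma=R+kA,$$
where $R$ is a non-empty smooth curve and $A$ is an effective divisor. Then $(X,R)$
is $k$-flexible.
\end{prop}

\begin{proof}
Write $\lambda=h/q$ with $h$ divisible by $k$. Since $B$ has positive genus, it has
an \'etale cover $B_1\to B$ of degree $q$. The fibre product $X_1:=X\times_BB_1$ is
connected, because the fibres of $f_1\colon X_1\to B_1$ are connected.

Over each point of $\Sigma$ choose $h$ of its $q$ preimages, and let $\Sigma_1$ be
the sum of the chosen points. Then $f_1^*\Sigma_1=R_1+kA_1$, where $R_1$ consists
of $h$ disjoint copies of $R$ and $A_1$ of $h$ copies of $A$. So (i) holds. The
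degree of $\Sigma_1$ is divisible by $k$, hence $\OO_{B_1}(\Sigma_1)$ is a $k$-th
power. The same is then true of $\OO_{X_1}(R_1)=\OO_{X_1}(f_1^*\Sigma_1-kA_1)$.
\end{proof}

A second way to make a divisor divisible goes back to the examples of Kodaira and
Atiyah (\cite{Kod67}, \cite{Ati69}). It was applied to ball quotients in
\cite{ST22}.

\begin{lem}\label{cup}
Let $R$ be a divisor on a surface $X$ whose class in $H^2(X,\Q)$ is a linear
combination of cup products of classes of degree one. For every $k\geq1$ there is
an \'etale cover $p\colon X'\to X$ such that $p^*\OO_X(R)$ is a $k$-th power.
\end{lem}

\begin{proof}
For some $m\geq1$ we have $m[R]=\sum\alpha_i\cup\beta_i$ in $H^2(X,\Z)$, with
$\alpha_i,\beta_i\in H^1(X,\Z)$. On the abelian cover with group $H_1(X,\Z/mk)$
each $\alpha_i$ becomes divisible by $mk$. There the pull-back of $[R]$ is
$k\xi+\tau$, with $\xi,\tau$ integral and $m\tau=0$.

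The class $\tau$ is the Bockstein of a class of degree one with coefficients in
$\Z/m$, so it vanishes on a further \'etale cover $X'$. Thus $p^*[R]=k\xi'$ in
$H^2(X',\Z)$. The class $\xi'$ has type $(1,1)$, hence $\xi'=c_1(\mathcal L)$ for a
line bundle $\mathcal L$. Finally $p^*\OO_X(R)\otimes\mathcal L^{-k}$ lies in the
divisible group $\Pic^0(X')$.
\end{proof}

\begin{prop}\label{graphs}
Let $C$ be a curve of genus $g\geq2$ and let $R\subset C\times C$ be a non-empty
disjoint union of graphs of automorphisms. Then $(C\times C,R)$ is $k$-flexible for
every $k$.
\end{prop}

\begin{proof}
Write $\lambda=h/q$ and let $C'\to C$ be the abelian cover with group
$H_1(C,\Z/q)$. Then $C'\times C'\to C\times C$ has group $(\Z/q)^{4g}$, and the
fundamental group of a graph maps onto a subgroup of order $q^{2g}$. So each graph
has $q^{2g}$ components above it, all of the same degree. Choose $hq^{2g-1}$ of
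them for each graph and call $R'$ the union.

By the K\"unneth formula, $H^2(C'\times C',\Q)$ is spanned by cup products of
classes of degree one. We take for $X_1$ the cover of $C'\times C'$ given by
Lemma~\ref{cup} for $R'$, and for $R_1$ the preimage of $R'$.
\end{proof}

\section{Constructing covers of a ball quotient}\label{construction}

Let $Y=\overline M_{0,5}$ be the del Pezzo surface of degree $5$. It contains ten
$(-1)$-curves $D_{ij}=D_{ji}$, indexed by the pairs in $\{1,\ldots,5\}$. Two
distinct ones meet, transversally and in one point, exactly when their pairs are
disjoint. Their sum $D$ is linearly equivalent to $-2K_Y$.

Forgetting the $m$-th marked point gives a conic bundle $f_m\colon Y\to\PP^1$. Its
three singular fibres are the divisors $D_{ij}+D_{kl}$ with
$\{i,j,k,l,m\}=\{1,\ldots,5\}$. The five fibre classes have square $0$ and pairwise
product $1$, so they form a basis of $H^2(Y,\Q)$.

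\begin{defi}
Let $n=(n_{ij})$ be a system of ten positive integers, called \emph{weights}. A
cover $X\to Y$ adapted to $D$ has \emph{type $n$} if its ramification index is
$n_{ij}$ along every curve over $D_{ij}$. We denote by $n(a,b)$ the system with
$n_{ij}=a$ for $i,j\leq4$ and $n_{i5}=b$.
\end{defi}

\begin{lem}\label{chern}
Let $X\to Y$ have type $n$ and put $y_{ij}:=1/n_{ij}$. Let $P$ be the sum of the
products $y_{ij}y_{kl}$ over the fifteen double points $D_{ij}\cap D_{kl}$ of $D$.
Then $c(X)=\deg(X\to Y)\cdot c(n)$, where
$$c(n):=\Big(5-2\sum y_{ij}-\sum y_{ij}^2+2P,\ \ 2-\sum y_{ij}+P\Big).$$
\end{lem}

\begin{proof}
The class $K_X$ is numerically the pull-back of
$$K_Y+\sum(1-y_{ij})D_{ij}\equiv-K_Y-\sum y_{ij}D_{ij},$$
which gives the first entry.

The open set $Y\setminus D$ has Euler number $2$, and each $D_{ij}$ minus its three
double points has Euler number $-1$. The number of preimages of a point, divided by
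the degree, is $1$ on $Y\setminus D$. It is $y_{ij}$ on the open part of $D_{ij}$
and $y_{ij}y_{kl}$ at a double point. This gives the second entry.
\end{proof}

In particular
\begin{equation}\label{values}
\begin{split}
c(n(4,N))&=\Big(2-\frac2N-\frac4{N^2},\ \frac{11}{16}-\frac1N\Big),\\
c(n(N,N))&=\frac1{N^2}\big(5(N-2)^2,\ 2N^2-10N+15\big).
\end{split}
\end{equation}

We use the following case of the uniformization theorem of Picard and
Deligne--Mostow.

\begin{thm}[\cite{DM86}, see also \cite{BHH87}]\label{DM}
Let $\mu_1,\ldots,\mu_5\in(0,1)$ have sum $2$, and assume that all the numbers
$n_{ij}:=(1-\mu_i-\mu_j)^{-1}$ are positive integers. Then
$Y\cong\Gamma\backslash\BB^2$ for a cocompact lattice
$\Gamma\subset\mathrm{PU}(2,1)$. The stabilizer of a point of $\BB^2$ lying over
$y\in Y$ is a product of cyclic groups, one for each $D_{ij}$ through $y$. The
factor of $D_{ij}$ is generated by a complex reflection of order $n_{ij}$ whose
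mirror lies over $D_{ij}$.
\end{thm}

For $m=1,\ldots,5$, let $F_m\to\PP^1$ be the $(\Z/4)^2$-cover ramified with index
$4$ over the three critical values of $f_m$. The curve $F_m$ is the Fermat quartic,
of genus $3$.

\begin{lem}\label{M}
There is a ball quotient $M$ with a cover $M\to Y$ of type $n(4,8)$ such that:
\begin{itemize}
\item[a)] the components of the preimage $\Delta$ of $D$ are smooth totally
geodesic curves meeting orthogonally;
\item[b)] for every $m$, the composite $M\to Y\xrightarrow{f_m}\PP^1$ factors
through $F_m$.
\end{itemize}
\end{lem}

\begin{proof}
Apply Theorem \ref{DM} to $\mu=(\frac38,\frac38,\frac38,\frac38,\frac12)$, whose
weights are $n(4,8)$. By Selberg's lemma $\Gamma$ has a torsion-free subgroup of
finite index, which gives a ball quotient of this type. Mirrors are totally
geodesic, and distinct mirrors of commuting reflections meet orthogonally. So a)
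holds.

Choose a coordinate $t$ on $\PP^1$ in which the critical values of $f_m$ are
$0,1,\infty$. All the weights are multiples of $4$, so the divisors of $t$ and
$t-1$ on our ball quotient are divisible by $4$. Adjoining fourth roots of these
functions, for all $m$, defines an \'etale cover which also satisfies b).
\end{proof}

From now on $M$ and $\Delta$ are fixed, and $N$ is a positive multiple of $8$. The
type of a cover of $M$ adapted to $\Delta$ means the type of its composite with
$M\to Y$.

\begin{lem}\label{start}
There is a cover of $M$, adapted to $\Delta$, of type $n(4,N)$.
\end{lem}

\begin{proof}
The four curves $D_{i5}$ are disjoint, so their reduced preimage $R\subset M$ is
smooth. The divisor $8R$ is pulled back from $Y$. By Lemma \ref{M}\,b), the class
of $R$ is therefore a rational combination of classes pulled back from the groups
$H^2(F_m,\Q)$, and these are cup products of classes of degree one. By
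Lemma~\ref{cup}, some \'etale cover of $M$ has a cyclic cover of degree $N/8$
branched along the preimage of $R$.
\end{proof}

\subsection{How to raise a weight gradually}

\begin{lem}\label{raise}
Let $X\to M$ be adapted to $\Delta$ and of type $n$, with $n_{l5}=N$ for all
$l\leq4$. Assume that $n_{ij}=4$ for some $i,j\leq 4$, and let $n'$ be obtained
from $n$ by replacing this weight by $N$. For every rational $\lambda\in[0,1]$
there is a cover $S_\lambda\to M$ adapted to $\Delta$ with
$$\frac{c(S_\lambda)}{\deg(S_\lambda\to Y)}=(1-\lambda)\,c(n)+\lambda\,c(n').$$
Moreover $S_1$ has type $n'$.
\end{lem}

\begin{proof}
Let $\{l,m\}=\{1,2,3,4\}\setminus\{i,j\}$ and $k:=N/4$. The divisor $D_{ij}+D_{l5}$
is the fibre of $f_m$ over a point $t_0$. Let $R$ and $A$ be the reduced preimages
in $X$ of $D_{ij}$ and $D_{l5}$. Both are smooth, and $t_0$ pulls back to $4R+NA$
on $X$.

Consider the Stein factorization $X\xrightarrow{f}B\to F_m$ of the map given by
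Lemma \ref{M}\,b). The genus of $B$ is at least $3$. Since $F_m\to\PP^1$ has index
$4$ over $t_0$, the pull-back of $t_0$ to $B$ is $4\Sigma$ for an effective divisor
$\Sigma$, and
$$f^*\Sigma=R+kA.$$

We claim that $\Sigma$ is reduced. The fibre product $Y\times_{\PP^1}B$ is flat
over $B$ with irreducible general fibre, hence irreducible. So the finite map from
$X$ to it is surjective, and each fibre of $f$ over a point of $\Sigma$ maps onto
$D_{ij}\cup D_{l5}$. Such a fibre contains a component of $R$, which has
multiplicity one in $f^*\Sigma$. This proves the claim.

By Proposition \ref{fibre} the pair $(X,R)$ is $k$-flexible. The resulting covers
$S_\lambda$ are adapted to $\Delta$. For $\lambda=1$ every curve over $R$ is
ramified with index $k$, so $S_1$ has type $n'$. By Lemma \ref{interp} the left
hand side of the formula is an affine function of $\lambda$. By Lemma \ref{chern}
its values at $0$ and $1$ are $c(n)$ and $c(n')$.
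\end{proof}

\begin{prop}\label{covers}
For every rational $r\in(5/2,3]$ there is a cover $S\to M$ adapted to $\Delta$ with
$c_1^2(S)=r\,c_2(S)$.
\end{prop}

\begin{proof}
Start from the cover of Lemma \ref{start} and raise the six weights equal to $4$
one after the other by Lemma \ref{raise}. We obtain a polygonal path in $\R^2$ with
rational vertices, going from $c(n(4,N))$ to $c(n(N,N))$. Each rational point of
the path is a positive multiple of $c(S)$ for some cover $S\to M$ adapted to
$\Delta$.

Let $\sigma_N$ and $\tau_N$ be the slopes of the first and last vertex. If $r$ is
rational and $\tau_N\leq r\leq\sigma_N$, the linear form $(x,y)\mapsto x-ry$ is
non-negative at the first vertex and non-positive at the last. It therefore
vanishes at a rational point of the path.

By \eqref{values} we have $\sigma_8=3$ and $\tau_8=20/7$, which settles the case
$r\geq20/7$. For $N\geq8$,
$$7\Big(2-\frac2N-\frac4{N^2}\Big)-20\Big(\frac{11}{16}-\frac1N\Big)
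=\frac14+\frac6N-\frac{28}{N^2}>0,$$
so $\sigma_N>20/7$. Since $\tau_N$ tends to $5/2$, every $r\in(5/2,20/7]$ lies in
$[\tau_N,\sigma_N]$ for large $N$.
\end{proof}

\section{The K\"ahler metric}\label{metric}

This section provides the metrics on the covers just constructed. Results of this
kind are due to Mostow and Siu (\cite{MS80}) and to Zheng (\cite{Zhe96}). Our
covers are not Galois, and different curves over one component of the branch locus
may have different indices. We therefore include a complete proof of the statement
we need.

\begin{thm}\label{negative}
Let $M$ be a ball quotient and let $\Delta\subset M$ be a union of smooth totally
geodesic curves meeting orthogonally. Let $\pi\colon S\to M$ be adapted to
$\Delta$. Then there is an orientation-preserving homeomorphism from $S$ to a
compact K\"ahler manifold of negative sectional curvature.
\end{thm}

The proof rests on three lemmas. The first is the standard description of curvature
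in action-angle coordinates (cf.\ \cite{Gui94}, \cite{Abr98}, \cite{Don05}).

Let $G(x)$ be the Hessian of a function $u$ on an open subset of $\R^2$. Assume
that $G$ is positive definite, put $H:=G^{-1}$ and consider
\begin{equation}\label{toric}
g=\frac14\sum G_{ij}\,dx_i\,dx_j+\sum H_{ij}\,d\theta_i\,d\theta_j,\qquad
\omega=\frac12\sum dx_i\wedge d\theta_i.
\end{equation}
Writing $\partial_a=\partial/\partial x_a$, define at each point an operator $L$ on
complex $2\times2$ matrices by
$$L(E)_{bk}:=\sum_{i,a}(\partial_a\partial_bH_{ik})\,E_{ia}.$$

\begin{lem}\label{operator}
The metric $g$ is K\"ahler with K\"ahler form $\omega$. At each point, $L$ is
self-adjoint for a Hermitian product that depends only on the value of $H$ there.
If the eigenvalues of $L$ are at least $\delta>0$, then the sectional curvatures at
that point are at most $-\delta$.
\end{lem}

\begin{proof}
Put $t_i:=\partial_iu$ and $w_i:=t_i/2+\sqrt{-1}\,\theta_i$. Then
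$g=\sum H_{ij}\,dw_i\,d\bar w_j$, and $H$ is the Hessian of the Legendre transform
$\Phi(t)$ of $u$. So $\Phi$ is a K\"ahler potential.

Denote the derivatives of $\Phi$ with respect to $t$ by subscripts. Since
$\partial/\partial t_j=\sum_aH_{ja}\partial_a$, we have
$$\Phi_{ijkl}=\sum_{a,b}H_{ja}H_{lb}\,\partial_a\partial_bH_{ik}
+\sum_{a,b}G_{ab}\Phi_{jla}\Phi_{ikb}.$$
Hence the curvature tensor is
$$R_{i\bar jk\bar l}=-\Phi_{ijkl}+\sum_{a,b}G_{ab}\Phi_{jla}\Phi_{ikb}
=-\sum_{a,b}H_{ja}H_{lb}\,\partial_a\partial_bH_{ik}.$$

On tensors of type $(1,1)$ consider the Hermitian forms
$$\langle A,A'\rangle=\sum H_{il}H_{jk}A_{ij}\overline{A'_{lk}},\qquad
Q(A,A')=-\sum R_{i\bar jk\bar l}A_{ij}\overline{A'_{lk}}.$$
The formula for the curvature says that $Q(A,A')=\langle L(AH)H^{-1},A'\rangle$.
This proves that $L$ is self-adjoint as stated.

Finally, let $\xi,\eta\in\C^2$ be the coordinates of an orthonormal basis of a real
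$2$-plane, and put $A_{ij}=\xi_i\bar\eta_j-\eta_i\bar\xi_j$. The curvature of the
plane is $-Q(A,A)/2$, and $\langle A,A\rangle=2+2\,\omega(\xi,\eta)^2\geq2$.
\end{proof}

On $\BB^2$ put $x_i:=|z_i|^2/(1-|z|^2)$ and $\theta_i:=\arg z_i$. The function
$x_i$ is the squared hyperbolic sine of the distance from $\{z_i=0\}$. Off the
axes, the metric of the ball is \eqref{toric} with
$H_{ij}=x_i\delta_{ij}+x_ix_j$. We shall deform it to
\begin{equation}\label{model}
G_{ij}=\frac{\delta_{ij}}{\ph_i}-\frac1{1+x_1+x_2},\qquad
H_{ij}=\ph_i\delta_{ij}+\frac{\ph_i\ph_j}{W},
\end{equation}
where $\ph_i$ is a positive function of $x_i$ and $W:=1+x_1+x_2-\ph_1-\ph_2$. The
matrix $G$ is a Hessian for any choice of the $\ph_i$. Where $W>0$, the two
matrices are positive definite and inverse to each other. The ball is the case
$\ph_i=x_i$.

\begin{lem}\label{profile}
For every integer $a\geq1$ and every $\eps>0$ there is a smooth function
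$\ph=\ph_{a,\eps}$ on $[0,\infty)$ such that
$$\ph(x)=\frac xa\ \text{ near }0,\qquad \ph(x)=x\ \text{ for }x\geq\frac\eps2,
\qquad \frac1a\leq\ph'\leq2,\qquad \ph''\geq-\eps.$$
For $a=1$ we take $\ph(x)=x$.
\end{lem}

\begin{proof}
Let $\chi$ be smooth and non-increasing, equal to $1$ near $0$ and to $0$ on
$[1,\infty)$. Let $\beta\geq0$ be smooth and supported in $(\eps/4,\eps/2)$, with
$\int\beta=\int_0^\infty\chi$. Define $\ph$ by $\ph(0)=0$ and
$$\ph'(x)=1-\Big(1-\frac1a\Big)\big(\chi(x/\rho)-\rho\,\beta(x)\big).$$
All the conditions hold for small $\rho>0$.
\end{proof}

\begin{lem}\label{estimate}
Fix $a_0\geq1$. If $\eps$ is small enough and $\ph_i=\ph_{a_i,\eps}$ with
$a_1,a_2\leq a_0$, then the metric defined by \eqref{model} has sectional curvature
at most $-1/(4a_0^2)$ on the region $0<x_1,x_2<\eps$.
\end{lem}

\begin{proof}
On this region $0<\ph_i\leq2\eps$, so $W$ is close to $1$. Fix a point and put
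$p_i:=\ph_i'\in[1/a_0,2]$. By the chain rule
$$L=L_0+\ph_1''L_1+\ph_2''L_2,$$
where $L_0,L_1,L_2$ depend only on the values of $x_i,\ph_i,p_i$.

We can change the second derivatives $\ph_i''$ at the point arbitrarily without
changing these values. By Lemma \ref{operator}, the three operators are therefore
self-adjoint for one and the same Hermitian product.

Let $m\in\{1,2\}$. From $H=G^{-1}$ we get $\partial H_{ik}/\partial\ph_m=v_iv_k$,
where $v_i:=H_{im}/\ph_m$. So
$$L_m(E)_{bk}=\delta_{bm}\,v_k\sum_iv_iE_{im}.$$
This operator has rank one and trace $v_m^2=(1+\ph_m/W)^2\in[1,4]$. Being
self-adjoint, it satisfies $0\leq L_m\leq4$. Since $\ph_m''\geq-\eps$, we obtain
$L\geq L_0-8\eps$.

The entries of $L_0$ are polynomials in $x_i,\ph_i,p_i$ and $1/W$. At $x_i=\ph_i=0$
the operator $L_0$ becomes
$$L_*(E)_{bk}=p_bp_kE_{bk}+\delta_{bk}\,p_k\,(p_1E_{11}+p_2E_{22}).$$
The eigenvalues of $L_*$ are $p_1p_2$, twice, and the two eigenvalues of
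$$\begin{pmatrix}p_1^2&0\\0&p_2^2\end{pmatrix}
+\begin{pmatrix}p_1^2&p_1p_2\\p_1p_2&p_2^2\end{pmatrix}.$$
They are all at least $1/a_0^2$.

Eigenvalues depend continuously on the entries of a matrix, and $(p_1,p_2)$ ranges
over a compact set. So for small $\eps$ the eigenvalues of $L_0$, which are real,
are at least $1/(2a_0^2)$. Those of $L$ are then at least $1/(4a_0^2)$, and Lemma
\ref{operator} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{negative}]
Let $g_0$ and $J$ be the metric and the complex structure of $M$, and let $a_0$ be
the largest ramification index of $\pi$. For each component $\Delta_\alpha$ of
$\Delta$, let $x_\alpha$ be the squared hyperbolic sine of the distance from
$\Delta_\alpha$, and put $T_\alpha:=\{x_\alpha<\eps\}$. Choose $\eps$ as in Lemma
\ref{estimate}, and so small that:
\begin{itemize}
\item each $T_\alpha$ is an embedded tube, and each component of
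$\pi^{-1}(T_\alpha)$ contains exactly one curve over $\Delta_\alpha$;
\item the tubes meet only in disjoint neighbourhoods of the double points, each
identified with $\{x_1,x_2<\eps\}\subset\BB^2$, over which every component of the
cover has the form $z_i=u_i^{a_i}$.
\end{itemize}
The second condition is where orthogonality is used.

\smallskip
\emph{The metric off $\pi^{-1}(\Delta)$.} Consider \eqref{model} with $\ph_2=x_2$.
Put $x:=x_1$ and $\kappa:=1/\ph_1-1/x$. Then $G$ differs from the matrix of the
ball only in the entry $G_{11}$, by $\kappa$. For the matrix $H$ of the ball we
have $H_{11}=x(1+x)$ and $\sum_jH_{1j}\,d\theta_j=\pm\frac12\,dx\circ J$. Inverting
a rank one perturbation, we find
\begin{equation}\label{tube}
g=g_0+\frac\kappa4\Big(dx^2-\frac{(dx\circ J)^2}{1+\kappa x(1+x)}\Big).
\end{equation}
This expression involves only $g_0$, $J$ and the function $x$, so it does not
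depend on the coordinates of the ball.

We now define $g$ on $S\setminus\pi^{-1}(\Delta)$. Outside the preimages of the
tubes it is $\pi^*g_0$. On the tube around a curve of index $a$, away from the
other tubes, it is given by \eqref{tube} with $\ph_1=\ph_{a,\eps}$. Where two tubes
meet, it is given by \eqref{model} with $\ph_i=\ph_{a_i,\eps}$.

These definitions fit together smoothly, because $\ph_{a,\eps}(x)=x$ for
$x\geq\eps/2$. The metric is K\"ahler, and its K\"ahler form $\omega$ is the
pull-back of that of $M$. Near a point lying in only one tube, we can choose the
coordinates of the ball so that $0<x_2<\eps$, and take $a_2=1$. So
Lemma~\ref{estimate} shows that the sectional curvature is at most $-1/(4a_0^2)$
everywhere on $S\setminus\pi^{-1}(\Delta)$.

\smallskip
\emph{Extension across $\pi^{-1}(\Delta)$.} Every point of $\pi^{-1}(\Delta)$ lies
in a chart in which $z_i=u_i^{a_i}$ and $g$ is given by \eqref{model}, with $a_2=1$
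if only one curve is present. Put
$$\zeta_i:=\sqrt{a_ix_i}\;e^{\sqrt{-1}\,\theta_i/a_i}
=\frac{\sqrt{a_i}\,|u_i|^{a_i-1}u_i}{\sqrt{1-|z|^2}}.$$
The map $(\zeta_1,\zeta_2)$ is a topological chart on $S$, and it is smooth with
smooth inverse off $\pi^{-1}(\Delta)$. In this chart $\omega$ is the standard
symplectic form of $\C^2$, and
$$g=\sum_i\Big(\frac{dx_i^2}{4\ph_i}+\ph_i\,d\theta_i^2\Big)
-\frac{(dx_1+dx_2)^2}{4(1+x_1+x_2)}
+\frac{(\ph_1\,d\theta_1+\ph_2\,d\theta_2)^2}{W}.$$

Near $x_i=0$ we have $\ph_i=x_i/a_i$. There the $i$-th bracket equals
$|d\zeta_i|^2$, and $\ph_i\,d\theta_i=\mathrm{Im}(\bar\zeta_i\,d\zeta_i)/a_i$.
Since $x_i=|\zeta_i|^2/a_i$, the tensor $g$ extends smoothly to the chart. By
continuity its volume form is $\omega^2/2$, so it is positive definite. Again by
continuity it is K\"ahler and satisfies the same curvature bound.

The transition maps between these charts are homeomorphisms, and they are
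isometries off a finite union of submanifolds of real codimension two. Hence they
preserve distances locally, and they are smooth by the theorem of Myers and
Steenrod. We have thus made the topological manifold $S$ into a K\"ahler manifold
of negative curvature. Its orientation is given by $\omega^2$, so it is the
orientation of $S$.
\end{proof}

\section{The slopes of the surfaces}\label{slopes}

We now combine the previous sections and prove the result announced in the
introduction.

\begin{thm}\label{main}
For every rational $r\in[2,3]$ there is an aspherical surface $S$ with ample
canonical bundle and slope $r$, which admits a locally $\mathrm{CAT}(0)$ length
metric. If $r>5/2$, then $S$ can be chosen to have a K\"ahler metric of negative
sectional curvature.
\end{thm}

\begin{rem}\label{known}
For $r\leq8/3$, aspherical surfaces of slope $r$ can also be obtained by applying
Sommese's base change to the Kodaira fibration of \cite{CR09}. The main new points
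are the interval $(8/3,3)$ and the statement on negative curvature. The covers of
type $n(N,N)$ have the slopes of Hirzebruch's Kummer covers of the complete
quadrangle (\cite{Hir83}). Negatively curved metrics on covers of this kind were
studied by Zheng (\cite{Zhe99}). Our surfaces fill the gaps between these slopes.
\end{rem}

\begin{rem}\label{ST}
Stover and Toledo (\cite{ST22}) construct cyclic covers of \'etale covers of
congruence ball quotients of simple type, branched along totally geodesic divisors.
Their theorem, which relies on automorphic forms, offers another way to ramify
along part of the preimage of a curve. Proposition \ref{fibre} is elementary and
requires no arithmetic hypothesis.
\end{rem}

\begin{rem}\label{open}
A compact K\"ahler surface of non-positive sectional curvature satisfies
$c_1^2\geq2c_2$ (\cite{Zhe95}). We do not know whether this holds for all
aspherical surfaces. Nor do we know which rational numbers in $(2,5/2]$ are slopes
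of negatively curved K\"ahler surfaces.
\end{rem}

\subsection{Slopes greater than $5/2$}

Let $r\in(5/2,3]$ be rational. Proposition~\ref{covers} gives a cover $S'\to M$
adapted to $\Delta$ with $c_1^2(S')=r\,c_2(S')$. By Lemma \ref{M}\,a) and Theorem
\ref{negative}, there is an orientation-preserving homeomorphism from $S'$ to a
compact K\"ahler manifold $S$ of negative sectional curvature.

The Ricci curvature of $S$ is negative, so $K_S$ is ample and $S$ is projective.
The metric is locally $\mathrm{CAT}(0)$, and $S$ is aspherical by the theorem of
Cartan and Hadamard. The Chern numbers of a surface are determined by its Euler
number and its signature. Hence $S$ has slope $r$.

\subsection{The remaining slopes}

We use a configuration of three graphs found by Catanese and Rollenske
(\cite{CR09}).

\begin{lem}\label{three}
The curve $C\colon y^2=x^5-x$ of genus $2$ has three automorphisms with pairwise
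disjoint graphs.
\end{lem}

\begin{proof}
The group $\mathrm{Aut}(C)\cong\mathrm{GL}_2(\mathbb F_3)$ acts faithfully and
unitarily on $H^0(C,K_C)$. Its commutator subgroup $\mathrm{SL}_2(\mathbb F_3)$
therefore acts as the binary tetrahedral subgroup of $\mathrm{SU}(2)$. We identify
it with the group of unit Hurwitz quaternions.

By the Lefschetz formula, an element $q\neq1$ of this group has
$2-4\,\mathrm{Re}(q)$ fixed points on $C$. The elements
$$q_1=1,\qquad q_2=\tfrac12(1+\mathbf i+\mathbf j+\mathbf k),\qquad
q_3=\tfrac12(1+\mathbf i+\mathbf j-\mathbf k)$$
satisfy $\mathrm{Re}(q_a^{-1}q_b)=1/2$ for $a\neq b$. So their graphs are disjoint.
\end{proof}

Let $X:=C\times C$ and let $R$ be the union of the three graphs. Then
$$c(X)=(8,4),\qquad K_X\cdot R=12,\qquad R^2=e(R)=-6,$$
so $\gamma_3(X,R)=(40/3,4)$. By Proposition \ref{graphs} and Lemma \ref{interp},
for each rational $\lambda\in[0,1]$ we get a surface $S_\lambda$ of slope
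$$\frac{8+40\lambda/3}{4+4\lambda}=\frac{6+10\lambda}{3+3\lambda}.$$
These are all the rational numbers in $[2,8/3]$.

The branch curve of $S_\lambda\to X_1$ is unramified over the first factor $C$.
Hence the composite $S_\lambda\to C\times C\to C$ is a proper submersion, and so a
fibre bundle. Each component of a fibre dominates the second factor and has genus
at least $2$. The homotopy exact sequence shows that $S_\lambda$ is aspherical.

Since $S_\lambda$ is finite over $C\times C$, it is of general type and contains no
rational curve. So its canonical bundle is ample.

Finally, the branch curve is totally geodesic for the pull-back of the product of
the hyperbolic metrics. A finite cover of a closed non-positively curved Riemannian
manifold, branched along a totally geodesic submanifold of codimension two, is
locally $\mathrm{CAT}(0)$ for the induced length metric (\cite[4.4]{Gro87}).

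As $8/3>5/2$, this completes the proof of Theorem \ref{main}. \qed

\end{document}
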